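\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Boundary estimates and compactness]{Boundary estimates and compactness for conformally compact Einstein manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, near its conformal infinity, a conformally compact Einstein metric of dimension $n+1\ge4$ is controlled by the boundary metric alone. The estimate is local, starts from $C^{2,\alpha}$ data, and assumes nothing about the Yamabe constant or about the curvature and topology of the filling. If the boundary metrics converge to a conformal class of non-negative Yamabe type containing no Ricci-flat metric, the fillings subconverge away from a compact set of codimension at least four. In dimension four they have finitely many diffeomorphism types, and a homological condition excludes the singular set.
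\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the extent to which a conformally compact Einstein metric is controlled by its conformal infinity. The compactness theorem of Chang and Ge \cite{CG1} assumes bounds on the boundary metric, on a non-local boundary tensor, and on two Yamabe constants of the filling. We show that the first bound is enough, and we treat all dimensions.

Let $\bar X$ be a compact connected manifold of dimension $n+1\ge4$, with interior $X$ and boundary $M$. We call $(X,g^+)$ \emph{conformally compact Einstein} (CCE) if $\Ric_{g^+}=-ng^+$, the metric has a $C^2$ conformal compactification, and its conformal infinity contains a smooth metric $h$. By \cite[Theorem A]{CDLS}, on some collar of $M$,
\begin{equation}\label{normal}
g^+=\rho^{-2}(d\rho^2+h_\rho),\qquad h_\rho=h-\rho^2A_h+\cdots .
\end{equation}
Here $A_h$ is the Schouten tensor, with trace $J=R_h/(2n-2)$. The family $h_\rho$ is smooth in $\rho$ for odd $n$, and smooth in $(\rho,\rho^n\log\rho)$ for even $n$. We give $\bar X$ the smooth structure of this collar. The coefficient $g^{(n)}$ of $\rho^n$ is not formally determined by $h$. For $n=3$, the non-local tensor of \cite{CG1} is $S=-\frac32g^{(3)}$.

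Write $\Delta_+$ for the Laplacian of $g^+$. The \emph{Fefferman--Graham (FG) compactification} is $e^{2w}g^+$, where $-\Delta_+w=n$ and $w-\log\rho\to0$ at $M$ \cite{FG}. We denote the Yamabe constant of the boundary by $Y(M,[h])$. If $n=3$ and $g$ is the FG compactification, we put
\[
Y(X,M,[g])=\inf_{U\ne0}\ \|U\|_{L^4(g)}^{-2}\int_X\Big(|\nabla U|^2+\frac16R_gU^2\Big)dv_g .
\]

Theorem 1.1 of \cite{CG1} concerns an oriented $4$-manifold with boundary $\Sp^3$ and boundary Yamabe metrics of non-negative scalar curvature. It gives $C^{k+2,\alpha}$ compactness of the FG compactifications, for $k\ge2$, under five hypotheses: (1) $C^{k+3}$ compactness of the boundary metrics; (2) non-concentration of $S$ in $L^1$; (3) $H_1(X;\Z)=H_2(X;\Z)=0$; (4) a positive lower bound for $Y(X,M,[g])$; (5) a positive lower bound for its boundary analogue.

For positive Yamabe type, Chang, Ge and Qing \cite{CGQ} removed (4) and (5). Chang and Ge \cite{CG2} then replaced (2) by an $L^2$ bound on the Weyl tensor $W$, and allowed other boundaries when $H_2(X;\Z)=H^2(X;\Z)=0$. Loren \cite{Lo} has removed the Weyl bound for the $4$-ball, for boundary metrics of positive scalar curvature that are compact in $C^{k,\alpha}$, $k\ge6$. Closely related results were obtained independently by Mazurowski, Wang, Yao and Zhou \cite{MWYZ}, who also report a similarly strengthened version of \cite{CG2}. These results are four-dimensional and use positivity of the conformal infinity. In higher dimensions there is a perturbative compactness theorem \cite{CGJQ}, and there are Liouville theorems under curvature decay assumptions \cite{LW,CG3}. Earlier assertions of Anderson are discussed in Remark \ref{anderson}.

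For non-integer $s>0$ we write $C^s=C^{\lfloor s\rfloor,s-\lfloor s\rfloor}$. We call $s$ \emph{admissible} if it is not an integer, $s>2$, and, when $n$ is even, $s<n-1$. Our first main result is a local estimate.

\begin{theo}\label{thmlocal}
Let $s$ be admissible and $\Lambda\ge1$. There are $r,C>0$, depending only on $n,s,\Lambda$, with the following property. Let $(X,g^+)$ be any CCE manifold of dimension $n+1$. Let $y$ be local coordinates on $M$, ranging over $B_1\subset\R^n$, in which
\[
h\ge\Lambda^{-1}\delta,\qquad \|h\|_{C^s(B_1)}\le\Lambda .
\]
Then $y$ extends to coordinates $(x,y)\in[0,r)\times B_r$ on an open subset of $\bar X$ in which $g=x^2g^+$ satisfies
\[
g|_{x=0}=dx^2+h,\qquad g\ge C^{-1}\delta,\qquad \|g\|_{C^s([0,r)\times B_r)}\le C .
\]
\end{theo}

\begin{coro}\label{corS}
If $n$ is odd and $s>n$, then in Theorem \ref{thmlocal} we have $\|g^{(n)}\|_{C^{s-n}(B_{1/2})}\le C(n,s,\Lambda)$. In particular, hypothesis (2) of \cite{CG1} follows from hypothesis (1).
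\end{coro}

The global results use two conditions.
\begin{itemize}
\item[(H)] The $(X_i,g_i^+)$ are CCE manifolds with a common connected boundary $M^n$. Their conformal infinities have smooth representatives $h_i$ that are bounded in $C^s$, for an admissible $s$, and converge uniformly to a metric $h$.
\item[(P)] $Y(M,[h])\ge0$, and $[h]$ contains no Ricci-flat metric.
\end{itemize}
The manifolds $X_i$ may vary, and (P) concerns only the limit $h$.

\begin{theo}\label{thmall}
Assume (H) and (P). With suitable base points, a subsequence of $(X_i,g_i^+)$ converges in the pointed Gromov--Hausdorff sense to a space $X_\infty$. Outside a compact set of Hausdorff codimension at least four, $X_\infty$ is an Einstein manifold and the convergence is smooth. Moreover, $X_\infty$ is the union of a compact set and a collar $(0,r)\times M$. In corresponding collars of the $X_i$, the metrics $x^2g_i^+$ converge in $C^{s'}([0,r)\times M)$ for all $s'<s$.
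\end{theo}

Let $g_i$ be the FG compactification determined by $h_i$. We say that the $g_i$ \emph{subconverge} if, along a subsequence, there are a compact manifold $\bar X_\infty$ and diffeomorphisms $F_i:\bar X_\infty\to\bar X_i$, equal to the identity on $M$, such that $F_i^*g_i$ converges to a Riemannian metric in $C^{s'}(\bar X_\infty)$ for all $s'<s$. For even $n$, the $F_i$ are only required to be $C^2$ at $M$.

\begin{theo}\label{thm4}
Let $n=3$ and assume (H). Suppose that the $X_i$ are oriented and that
\begin{equation}\label{top}
H_2(M;\F)\to H_2(\bar X_i;\F)\quad\text{is onto for every field }\F .
\end{equation}
Then the $g_i$ subconverge, provided any one of the following holds:
\begin{enumerate}[(a)]
\item condition (P);
\item $\inf_iY(X_i,M,[g_i])>0$;
\item $\sup_i\chi(\bar X_i)<\infty$, and the volumes of the unit balls of all $(X_i,g_i^+)$ have a positive lower bound.
\end{enumerate}
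\end{theo}

Since $\Sp^3$ has no flat metric, case (a) with $k+2+\alpha<s<k+3$ gives \cite[Theorem 1.1]{CG1} without (2), (4) and (5). It also gives \cite[Theorem 1.7]{CG1} without the hypothesis on the $T$-curvature. Condition \eqref{top} is weaker than the homological hypotheses of \cite{CG1,CGQ,CG2}; for example, it holds for $D^2\times\Sp^2$. The next two consequences need no homological hypothesis.

\begin{coro}\label{corfinite}
Let $n=3$ and assume (H) and (P). Then $\int_{X_i}|W|^2$ is bounded, the limit in Theorem \ref{thmall} is an orbifold with finitely many singular points, and the $\bar X_i$ have finitely many diffeomorphism types. In particular, a smooth conformal class satisfying (P) has CCE fillings of only finitely many diffeomorphism types.
\end{coro}

\begin{coro}\label{corodd}
Let $n$ be even and assume (H) and (P). If the $X_i$ are oriented and the conformal invariants $\int_{X_i}|W|^{(n+1)/2}$ are bounded, then the $g_i$ subconverge.
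\end{coro}

\begin{rema}
Flat metrics must be excluded in Theorem \ref{thm4}(a). A fixed flat $3$-torus has infinitely many fillings by $D^2\times T^2$, which satisfy \eqref{top} and degenerate to a cusp \cite{An2}. Condition (c) holds along any convergent subsequence. So on a fixed oriented $4$-manifold satisfying \eqref{top}, collapse is the only obstruction to compactness, whatever the sign of the Yamabe constant. We do not decide when collapse occurs for negative Yamabe type.
\end{rema}

\begin{rema}\label{anderson}
Condition \eqref{top} is due to Anderson \cite{An3}. For a fixed $4$-manifold and more regular data, that paper asserts boundary estimates and compactness statements of the kind in Theorem \ref{thm4}, including essentially case (a). Chang and Ge \cite{CG1} record that they could not follow some of its key estimates, and that its topological step was questioned in \cite{AES}. We use none of those statements. The higher-dimensional results, and the independence of our estimates from the topology of the filling, go beyond them.
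\end{rema}

We now describe the method and its sources. Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS} compared the volume growth of a filling with the Sobolev constant of its boundary. This comparison underlies the Liouville theorems of \cite{CG2,Lo,MWYZ}. We localize it and apply it before passing to a limit, so that no sign condition is needed. We combine it with a boundary version of Anderson's harmonic radius argument \cite{An1}. The Bach equation used in \cite{CG1} is replaced by a triangular second order system that holds in every dimension. The diameter bound uses Lee's eigenfunction \cite{Lee}, and is a stable form of the results of \cite{WY,CaG}. Interior bubbles are excluded by the Gauss--Bonnet and signature formulas, as in \cite{AES,CG1}.

Section 2 contains a linear estimate and the basic identities. Section 3 proves an $\varepsilon$-regularity theorem. Section 4 carries out the blow-up analysis, first at the boundary and then in the interior. The results above are deduced in Section 5. An appendix explains how boundary charts are glued.

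\section{Calculus near the conformal infinity}

We write $z=(z^0,\dots,z^n)=(x,y)$ and $Q_r=(0,r)\times B_r$. Greek indices run from $1$ to $n$, and repeated Latin indices from $0$ to $n$. All exponents of function spaces are non-integers.

\subsection{A linear estimate}
Let $Q=(0,r)\times U$ with $U$ a ball, and let $t\in\R\setminus\Z$. We denote by $\cC^t(Q)$ the Fr\'echet space of smooth functions on $Q$ such that
\[
|\p^\ell u|\le C_\ell\,(1+x^{t-\ell})\qquad\text{for all }\ell\ge0 .
\]
Over a manifold we use a fixed finite atlas. We write $u=O_*(x^t)$ if $|\p^\ell u|\le C_\ell x^{t-\ell}$ for all $\ell$.

\begin{lemm}\label{spaces}
The following statements hold, with bounds.
\begin{enumerate}[(a)]
\item If $t'<t$, bounded subsets of $\cC^t$ are precompact in $\cC^{t'}$. If $t>0$, then $\cC^t\subset C^t(\bar Q)$, and every $f\in C^t(\bar U)$ is the boundary value of some $Ef\in\cC^t$.
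\item $\p\,\cC^t\subset\cC^{t-1}$ and $x\,\cC^t\subset\cC^{t+1}$. If $t>0$ and $u\in\cC^t$ vanishes at $x=0$, then $u/x\in\cC^{t-1}$.
\item If $t>0$ and $t'\le t$, then $\cC^t\cdot\cC^{t'}\subset\cC^{t'}$, and smooth functions of elements of $\cC^t$ lie in $\cC^t$. If also $t>1$, and $T\in\cC^t$ is a map between such domains with $T^0$ comparable to $x$, then composition with $T$ preserves $\cC^{t'}$.
\end{enumerate}
\end{lemm}

\begin{proof}
For the H\"older bound, integrate $\p^{\lceil t\rceil}u$ along a path from $z$ to $z'$ that rises to a height at least comparable to $|z-z'|$. Precompactness follows from the Arzel\`a--Ascoli theorem. To define $Ef$, extend $f$ to $\R^n$ and mollify at scale $x$. For the last claim in (b), let $v=\p_y^\ell u$. If $\ell<t$, then $v$ vanishes at $x=0$ and
\[
\p_x^k(v/x)=\int_0^1\lambda^k(\p_x^{k+1}v)(\lambda x,y)\,d\lambda ,
\]
which gives the required bound. The case $\ell>t$ and the remaining claims follow from the product and chain rules.
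\end{proof}

\begin{lemm}\label{linear}
Let $m\ge1$ be an integer, $t>1$, and $0<\kappa\le t+1$. Let
\[
P=x\,a^{jk}\p_j\p_k+b^j\p_j
\]
have coefficients in $\cC^t(Q_r)$, with $(a^{jk})$ uniformly positive, and with $a^{00}=1$ and $b^0=1-m$ at $x=0$. Let $u$ be continuous up to $x=0$, and suppose that
\[
u\in\cC^\tau\ \text{ for some }\tau>-1,\qquad u|_{x=0}\in C^\kappa,\qquad Pu\in\cC^{\kappa-1}.
\]
If $\kappa>m$, assume also that $u$ is smooth up to $x=0$. Then $u\in\cC^\kappa(Q_{r'})$ for $r'<r$. Each seminorm of $u$ is bounded linearly by finitely many seminorms of the three displayed data, uniformly for bounded and uniformly positive coefficients.
\end{lemm}

\begin{proof}
We shrink the domain finitely many times without comment.

\emph{Case 1: $\kappa<m$.} For an integer $1\le\ell<\kappa$ and $v\in\cC^{\kappa-\ell}$, Lemma \ref{spaces} gives
\[
P(x^\ell v)-\ell(\ell-m)x^{\ell-1}v\in x^\ell\,\cC^{\kappa-\ell-1}.
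\]
Start with $u_0=E(u|_{x=0})$, so that $P(u-u_0)\in\cC^{\kappa-1}$. If $P(u-u_0)=x^{\ell-1}v$ with $v\in\cC^{\kappa-\ell}$ and $\ell<\kappa$, add $x^\ell v/(\ell(\ell-m))$ to $u_0$ and increase $\ell$. We end with $u_0\in\cC^\kappa$ such that $u_1=u-u_0$ vanishes at $x=0$ and $Pu_1=O_*(x^{\kappa-1})$.

We may assume $\tau<0$ at first, so that $u_1=O_*(x^\tau)$. Put $\lambda=\min(\kappa,\tau+1)\in(0,m)$. For a cutoff $\chi(y)$ we have $P(\chi u_1)=O(x^{\lambda-1})$. For $x$ below a uniform constant,
\[
Px^\lambda\le-\tfrac12\lambda(m-\lambda)x^{\lambda-1}.
\]
The maximum principle gives $|\chi u_1|\le Cx^\lambda$. Interior Schauder estimates on balls of radius comparable to $x$ then give $u_1=O_*(x^\lambda)$. Replace $\tau$ by $\lambda$ and repeat until $\lambda=\kappa$.

\emph{Case 2: $\kappa>m$.} By induction on $\lfloor\kappa\rfloor$, the lemma holds for $\kappa-1$. Hence $u\in\cC^{\kappa-1}$. For a tangential derivative we have $\p_\alpha u\in\cC^{\kappa-2}$, where $\kappa-2>-1$, and
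\[
P\p_\alpha u=\p_\alpha Pu-(\p_\alpha a^{jk})\,x\p_j\p_ku-(\p_\alpha b^j)\p_ju\in\cC^{\kappa-2}.
\]
So $\p_\alpha u\in\cC^{\kappa-1}$, again by induction. The equation now gives $x\p_x^2u+(1-m)\p_xu\in\cC^{\kappa-1}$. For an integer $\ell>\kappa$, differentiating $\ell-1$ times in $x$ yields
\[
\p_x\big(x^{\ell-m}\p_x^\ell u\big)=O(x^{\kappa-m-1}).
\]
Since $u$ is smooth and $\ell>m$, integration from $x=0$ produces no boundary term, and $\p_x^\ell u=O(x^{\kappa-\ell})$. Thus all derivatives of order greater than $\kappa$ obey the required bounds. The others follow by integrating in $x$ from the interior.
\end{proof}

\subsection{Fefferman--Graham charts}
Let $U\subset M$ be open. A \emph{chart} is a $C^2$ embedding $\Phi:[0,r)\times U\to\bar X$ that maps $\{x>0\}$ smoothly into $X$ and satisfies $\Phi(0,y)=y$. We also require that its \emph{metric} $g=x^2\Phi^*g^+$ equal $dx^2+h$ at $x=0$. In a chart,
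\begin{equation}\label{lap}
x^{-1}\Delta_+=x\Delta_g-(n-1)g^{0j}\p_j,\qquad
x^{-1}(\Delta_+\log x+n)=\Delta_gx-n\,\frac{g^{00}-1}{x}.
\end{equation}
If $g\in\cC^t$ with $t>1$, the first expression is an operator as in Lemma \ref{linear} with $m=n$, and the second lies in $\cC^{t-1}$.

Given coordinates $y$ on $U$, we call the chart an \emph{FG chart} if
\begin{equation}\label{gauge}
\Delta_+\log x=-n,\qquad \Delta_+y^\alpha=0 .
\end{equation}
These conditions are preserved by affine changes of $y$. They are also preserved by the dilations $(x,y,h)\mapsto(\lambda x,\lambda y,\lambda^2h)$, which leave $g^+$ unchanged. We set
\[
\sigma=x^{-2}(g^{00}-1),\qquad \theta^\alpha=x^{-1}g^{0\alpha}.
\]
The next lemma is qualitative and asserts no uniform bounds.

\begin{lemm}\label{qual}
Let $x,y^\alpha$ solve \eqref{gauge} near an open subset of $M$. Suppose that $\omega=\log(x/\rho)$ and $y^\alpha$ extend continuously to $M$, with boundary values $0$ and the given coordinates. Then near $M$ they define an FG chart whose metric is $C^2$ up to $x=0$. For odd $n$, the chart and its metric are smooth. The functions $\sigma,\theta^\alpha$ are continuous up to $x=0$, with
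\begin{equation}\label{bv}
\sigma|_{x=0}=-\frac{2J}{n-2},\qquad \theta^\alpha|_{x=0}=\frac{\Delta_hy^\alpha}{n-2}.
\end{equation}
Such functions $x,y^\alpha$ exist near any compact subset of a coordinate domain.
\end{lemm}

\begin{proof}
For existence, take $x=e^w$ and the harmonic extensions of cutoffs of the $y^\alpha$. For odd $n$, these global solutions are smooth on $\bar X$ \cite{FG,GZ}.

In the coordinates of \eqref{normal}, the metric $\rho^2g^+$ lies in $\cC^t$ for all $t<n$. By interior estimates and Lemma \ref{linear}, so do $\omega$ and $y^\alpha$, locally. For even $n\ge4$ they are therefore $C^3$, and $g$ is $C^2$.

For odd $n$, each of $\omega,y^\alpha$ differs from a smooth function by a local harmonic function $u$ with zero boundary values. For a smooth cutoff $\chi$ on $\bar X$, represent $\chi u$ as the Green operator applied to $\Delta_+(\chi u)$. Away from the diagonal of $\bar X\times\bar X$, the Green kernel is $(\rho\rho')^n$ times a smooth function \cite{MM}. Hence $u\in\rho^nC^\infty$ in the interior of $\{\chi=1\}$.

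Finally, with $D=\rho\p_\rho$,
\begin{equation}\label{lapnormal}
\Delta_+=D^2-nD-(J\rho^2+o(\rho^2))D+\rho^2\Delta_{h_\rho}.
\end{equation}
Inserting Taylor expansions in \eqref{gauge} gives
\[
\omega=-\frac{J\rho^2}{2(n-2)}+o(\rho^2),\qquad
y^\alpha=y^\alpha|_M+\frac{\rho^2\Delta_hy^\alpha}{2(n-2)}+o(\rho^2)
\]
in the $C^2$ sense. Now use $g^{00}=|d\log x|^2_{g^+}$ and $\theta^\alpha=x^{-2}\langle d\log x,dy^\alpha\rangle_{g^+}$.
\end{proof}

\begin{lemm}\label{system}
In an FG chart put
\[
P_n=x\,g^{jk}\p_j\p_k+(g^{00}-n)\p_x,\qquad P_{n-2}=P_n+2g^{0j}\p_j .
\]
Take Hessians and inner products with respect to $g$. Then $\nabla^2x=0$ at $x=0$, and
\begin{align}
P_{n-2}\,\sigma&=2x^{-1}|\nabla^2x|^2-2nx\sigma^2,\label{e1}\\
P_{n-2}\,\theta^\alpha&=2\langle\nabla^2x,\nabla^2y^\alpha\rangle+xg^{\alpha j}\p_j\sigma-2(n-1)x\sigma\theta^\alpha,\label{e2}\\
P_n\,g^{\alpha\beta}&=2x\langle\nabla^2y^\alpha,\nabla^2y^\beta\rangle-2(n-1)x\theta^\alpha\theta^\beta.\label{e3}
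\end{align}
\end{lemm}

\begin{proof}
The conformal transformation law is
\begin{equation}\label{ricci}
\Ric_{g^+}=\Ric_g+(n-1)x^{-1}\nabla^2x+x^{-2}(x\Delta_gx-n|\nabla x|^2)g .
\end{equation}
By \eqref{lap} and \eqref{gauge}, it reduces to $\Ric_g=-(n-1)x^{-1}\nabla^2x$. Since $g$ is $C^2$, the first claim follows.

The operator $L=x^{-2}\Delta_+$ is the weighted Laplacian of $g$ with weight $x^{1-n}$. Its Bakry--\'Emery tensor is
\[
\Ric_g+(n-1)\nabla^2\log x=-(n-1)x^{-2}dx\otimes dx .
\]
Also $Ly^\alpha=0$ and $Lx=(g^{00}-n)/x$, so $xL=P_n$. The polarized weighted Bochner formula, applied to the coordinate functions, gives
\begin{equation}\label{bochner}
\begin{aligned}
Lg^{00}&=2|\nabla^2x|^2+2x^{-1}g^{0j}\p_jg^{00}-2nx^{-2}g^{00}(g^{00}-1),\\
Lg^{0\alpha}&=2\langle\nabla^2x,\nabla^2y^\alpha\rangle+x^{-1}g^{\alpha j}\p_jg^{00}-x^{-2}\big((2n-1)g^{00}-n\big)g^{0\alpha},\\
Lg^{\alpha\beta}&=2\langle\nabla^2y^\alpha,\nabla^2y^\beta\rangle-2(n-1)x^{-2}g^{0\alpha}g^{0\beta}.
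\end{aligned}
\end{equation}
Substitute $g^{00}=1+x^2\sigma$ and $g^{0\alpha}=x\theta^\alpha$.
\end{proof}

The operators $P_n$ and $P_{n-2}$ have the form in Lemma \ref{linear}, with $m=n$ and $m=n-2$ respectively.

\subsection{Distance functions}
For $p\in X$ let
\[
\Theta(p)=\lim_{R\to\infty}\frac{\Vol B_{g^+}(p,R)}{\Vol B_{\Hy^{n+1}}(R)} .
\]
By the Bishop--Gromov theorem the quotient is non-increasing in $R$, and $\Theta(p)\le1$. The next lemma goes back to \cite{DJ,LQS}. We include a proof, which follows the one given for $n=3$ in \cite{MWYZ}.

\begin{lemm}\label{busemann}
The function $u=d_{g^+}(p,\cdot)+\log\rho$ is Lipschitz up to $M$. Let $b_p=u|_M$ and $\varphi=e^{-(n-2)b_p/2}$. Then
\begin{gather}
\int_M\varphi^{\frac{2n}{n-2}}dv_h=2^{-n}|\Sp^n|\,\Theta(p),\label{mass}\\
-\Delta_h\varphi+\tfrac{n-2}2J\varphi\le n(n-2)\varphi^{\frac{n+2}{n-2}}\quad\text{weakly on }M.\label{sub}
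\end{gather}
\end{lemm}

\begin{proof}
Constants in this proof may depend on $g^+$ and $p$. Work in a thin collar that omits $p$ and on which $-\log\rho$ is convex. Along a geodesic from $p$, the function $\rho$ is non-increasing after the geodesic enters this collar. The tangential part $\xi$ of its momentum satisfies
\[
\frac d{dt}|\xi|^2_{h_\rho}=\dot\rho\,(\p_\rho h_\rho^{\alpha\beta})\xi_\alpha\xi_\beta ,
\]
so $\xi$ is bounded. Hence $|d_yu|\le C$ and $0\le Du\le1$ almost everywhere. The eikonal equation reads
\[
|du|^2_{g^+}=(Du)^2+\rho^2|d_yu|^2_{h_\rho}=2Du .
\]
It gives $Du=O(\rho^2)$, so $u$ is Lipschitz. Up to a fixed compact set, $B(p,R)=\{\rho>e^{u-R}\}$. Its volume is therefore asymptotic to $n^{-1}e^{nR}\int_Me^{-nb_p}dv_h$, which proves \eqref{mass}.

Laplacian comparison and \eqref{lapnormal} give $\Delta_+u\le\rho^2(2ne^{-2u}-J+o(1))$ weakly. For $U=e^{-(n-2)u/2}$, the eikonal equation gives $\Delta_+U+(n-2)DU=-\frac{n-2}2U\Delta_+u$. Dividing by $\rho^2$, we obtain
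\[
D(\rho^{-2}DU)+\Delta_{h_\rho}U\ge\tfrac{n-2}2JU-n(n-2)U^{\frac{n+2}{n-2}}-o(1).
\]
Test this against $f(y)\zeta(\log\rho)\,\rho^{-1}d\rho\,dv_h$, where $f,\zeta\ge0$ and $\int\zeta=1$. Let the support of $\zeta$ tend to $-\infty$ with $\int|\zeta'|\to0$. The first term tends to zero because $\rho^{-2}DU$ is bounded, and \eqref{sub} follows.
\end{proof}

\section{$\varepsilon$-regularity}

Fix an admissible $s$ and exponents with $2<t_1<\min(s,3)$ and $1<t_0<t_1-1$. Put $\varepsilon=1/(2n+2)$.

\begin{theo}\label{eps}
Suppose that an FG chart on $Q_1$ satisfies $\|g-\delta\|_{C^{t_0}(Q_1)}\le\varepsilon$, and that $\|h\|_{C^s(B_1)}\le\Lambda$. Then $g$ lies in a bounded subset of $\cC^s(Q_{1/2})$ that depends only on $n,s,t_0,\Lambda$.
\end{theo}

\begin{proof}
Again we shrink the domain finitely many times. Dilate an interior ball of radius comparable to $x$ to unit size. There \eqref{bochner} is a uniformly elliptic system with diagonal principal part, and $g$ is bounded in $C^{t_0}$. Schauder estimates bound all derivatives of the dilated metric. This metric differs from an affine function by $O(x^{t_0})$. By interpolation, $|\p^\ell g|\le C_\ell x^{t-\ell}$ for all $\ell\ge2$ and any fixed $t\in(1,t_0)$. So $g$ is bounded in $\cC^t$.

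It remains to show that a bound in $\cC^t$, with $1<t<s$, implies a bound in $\cC^{t'}$, where $t'=\min(t+1,s)>2$. By Lemmas \ref{spaces}, \ref{qual} and \ref{system},
\[
\nabla^2x,\ \nabla^2y^\alpha,\ \theta^\alpha,\ x\sigma\in\cC^{t-1},\qquad x^{-1}\nabla^2x,\ \sigma\in\cC^{t-2},
\]
and $t-2>-1$. By \eqref{bv}, the boundary values of $\sigma$, $\theta^\alpha$ and $g^{\alpha\beta}$ are bounded in $C^{s-2}$, $C^{s-1}$ and $C^s$ respectively. We apply Lemma \ref{linear} three times.
\begin{enumerate}
\item The right side of \eqref{e1} lies in $\cC^{t-2}\subset\cC^{t'-3}$. Hence $\sigma\in\cC^{t'-2}$.
\item The right side of \eqref{e2} now lies in $\cC^{t'-2}$. Hence $\theta^\alpha\in\cC^{t'-1}$.
\item The right side of \eqref{e3} lies in $\cC^t\subset\cC^{t'-1}$. Hence $g^{\alpha\beta}\in\cC^{t'}$.
\end{enumerate}
For odd $n$, the smoothness required in Lemma \ref{linear} comes from Lemma \ref{qual}. For even $n$, the condition $s<n-1$ gives $\kappa<m$ in each application. Since $g^{00}=1+x^2\sigma$ and $g^{0\alpha}=x\theta^\alpha$, the metric is bounded in $\cC^{t'}$.
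\end{proof}

\begin{lemm}\label{fix}
Suppose that a sequence of CCE manifolds has charts on $Q_3$ whose metrics tend to $\delta$ in $\cC^{t_1}$. Then for large $i$ there are FG charts on $Q_1$, for the same boundary metrics and boundary coordinates, whose metrics tend to $\delta$ in $C^{t_0}$.
\end{lemm}

\begin{proof}
We omit the index $i$ and put $P=x^{-1}\Delta_+$. By \eqref{lap}, the functions $f^0=x^{-1}(\Delta_+\log x+n)$ and $f^\alpha=Py^\alpha$ tend to zero in $\cC^{t_1-1}$. Also $Px\le-1$ for large $i$.

Solve $Pu^j=-f^j$ on $(a,3)\times B_3$ with zero Dirichlet data. The maximum principle gives $|u^j|\le x\sup|f^j|$. Letting $a\to0$, we obtain solutions on $Q_3$ with the same bound. By interior estimates and Lemma \ref{linear}, $u^j\to0$ in $\cC^{t_1}(Q_2)$.

The functions $(xe^{u^0},y^\alpha+u^\alpha)$ satisfy the hypotheses of Lemma \ref{qual}, and they tend to the identity in $C^{t_1}(\bar Q_2)$. Their inverses, restricted to $[0,1)\times B_1$, are the required charts.
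\end{proof}

\section{Blow-up analysis}

\subsection{The estimates to be proved}

\begin{theo}\label{collar}
Under the hypotheses of Theorem \ref{thmlocal}, there is an FG chart on $Q_r$ whose metric is uniformly positive and bounded in $\cC^s$. The radius and the bounds depend only on $n,s,\Lambda$.

Under (H), there are $r>0$ and charts $\Phi_i:[0,r)\times M\to\bar X_i$ whose metrics are uniformly positive and bounded in $\cC^s$. For odd $n$ these charts are smooth.
\end{theo}

Given these collars, we put
\[
K_i=X_i\setminus\Phi_i\big((0,r/2)\times M\big),\qquad \Sigma_i=\p K_i,
\]
and choose base points $p_i\in\Sigma_i$. The hypersurfaces $\Sigma_i$ have bounded diameter and uniformly bounded geometry nearby. In particular $\Vol B(p_i,1)\ge c>0$.

\begin{prop}\label{depth}
Under (H) and (P), there is $R$ such that $K_i\subset B(p_i,R)$ for all $i$.
\end{prop}

\begin{prop}\label{interior}
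Assume (H), with the $X_i$ oriented. Suppose either that $n=3$ and \eqref{top} holds, or that $n$ is even and $\int_{X_i}|W|^{(n+1)/2}$ is bounded. Then for each $R$ the curvature of $g_i^+$ is uniformly bounded on $B(p_i,R)$.
\end{prop}

\subsection{Blow-up at the boundary}

\begin{lemm}\label{hyperbolic}
Let $(X_i,g_i^+)$ be CCE manifolds with boundary coordinates ranging over balls that exhaust $\R^n$, in which $h_i\to\delta$ in $C^2_{\rm loc}$. Let $q_i\in X_i$ satisfy $b_{q_i}\le C$ on a fixed ball $B\subset\R^n$. Then $(X_i,g_i^+,q_i)$ converges smoothly to $\Hy^{n+1}$ in the pointed Cheeger--Gromov sense.
\end{lemm}

\begin{proof}
Let $\varphi_i$ be the function of Lemma \ref{busemann} for $q_i$. Put $N=2n/(n-2)$, $I_i=\int\varphi_i^N$ and $I=2^{-n}|\Sp^n|$, so that $I_i\le I$. Fix $f\in C_c^\infty(\R^n)$ with $f=1$ on $B$. Testing \eqref{sub} with $f^2\varphi_i$ and using H\"older's inequality, we get
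\[
\int|\nabla(f\varphi_i)|^2\le\|\nabla f\|_n^2\,I^{2/N}+\big(n(n-2)I_i^{2/n}+o(1)\big)\|f\varphi_i\|_N^2 .
\]
The sharp Sobolev constant of $\R^n$ is $n(n-2)I^{2/n}$. Since $h_i\to\delta$ on the support of $f$, it follows that
\[
\big(n(n-2)(I^{2/n}-I_i^{2/n})-o(1)\big)\|f\varphi_i\|_N^2\le\|\nabla f\|_n^2\,I^{2/N}.
\]
The bound on $b_{q_i}$ gives $\|f\varphi_i\|_N\ge c>0$, with $c$ independent of $f$. Logarithmic cutoffs make $\|\nabla f\|_{L^n(\R^n)}$ arbitrarily small. Hence $I_i\to I$, that is, $\Theta(q_i)\to1$.

Since $b_q\le b_{q_i}+d(q,q_i)$, the same argument shows that $\Theta\to1$ uniformly on $B(q_i,R)$ for each $R$. All balls centered there thus have almost the hyperbolic volume. Bounded Ricci curvature and almost Euclidean volume of small balls give a lower bound for the harmonic radius \cite[Section 3]{An1}. The Einstein equation then gives smooth subconvergence. Every limit is complete and attains equality in Bishop's inequality at all radii, so it is $\Hy^{n+1}$.
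\end{proof}

Call a pair $(\xi,a)$ \emph{good} if there is an FG chart on $(0,a)\times B_a(\xi)$ whose metric, after translation and dilation to $Q_1$, satisfies $\|g-\delta\|_{C^{t_0}(Q_1)}\le\varepsilon$. Otherwise call it \emph{bad}.

\begin{lemm}\label{good}
Let $(X_i,g_i^+)$ be CCE manifolds with boundary coordinates in which $\|h_i-\delta\|_{C^s(B_{R_i})}\to0$, where $R_i\to\infty$. Then $(0,1)$ is good for all large $i$.
\end{lemm}

\begin{proof}
Suppose that $(0,1)$ is bad along a subsequence. We pass to further subsequences freely.

\emph{Step 1. Choice of scale.} Fix a large $i$. By Lemma \ref{qual}, all pairs $(\xi,a)$ with $|\xi|\le R_i/4$ and $a$ sufficiently small are good. Start from $(0,1)$, and replace a bad pair $(\xi,a)$ by a bad pair $(\xi',a/2)$ with $|\xi'-\xi|\le aR_i/8$ whenever one exists. The centers stay in $\bar B_{R_i/4}$, so the process stops. Translate and dilate the last pair to $(0,1)$. We then have $\|h_i-\delta\|_{C^s(B_{R_i/2})}\to0$, the pair $(0,1)$ is bad, and $(\xi,1/2)$ is good whenever $|\xi|\le R_i/8$.

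\emph{Step 2. The limit is hyperbolic.} Fix $\xi\in\R^n$. For large $i$, Theorem \ref{eps} gives a chart $\Phi_{i,\xi}$ on $(0,1/4)\times B_{1/4}(\xi)$ whose metric is bounded in $\cC^s$, independently of $i$ and $\xi$. The vertical segment from $(1/8,y)$ down to $(x,y)$ has $g_i^+$-length at most $-\log x+C$. Also $x/\rho\to1$ at the boundary. Hence Lemma \ref{hyperbolic} applies to $q_i=\Phi_{i,\xi}(1/8,\xi)$. The metrics of these charts therefore subconverge to some $g_\xi\in\cC^s$ such that $g_\xi=\delta$ at $x=0$ and $x^{-2}g_\xi$ has constant curvature $-1$.

\emph{Step 3. A wide chart.} Compose $\Phi_{i,\xi}$ with the map that Lemma \ref{develop} associates with $g_\xi$. This gives charts on $(0,c)\times B_c(\xi)$, with $c$ independent of $\xi$, whose metrics are bounded in $\cC^s$ and tend to $\delta$. Finitely many of the balls $B_c(\xi)$ cover $\bar B_{30}$. By Lemma \ref{glue}, there are $c'\in(0,1)$ and charts $\Psi_i$ on $(0,c')\times B_{30}$ whose metrics tend to $\delta$ in $\cC^{t_1}$.

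\emph{Step 4. A deep chart.} Apply Lemma \ref{hyperbolic} at the points $\Psi_i(c'/2,0)$. Let $G_i$ be the resulting Cheeger--Gromov embeddings into $X_i$ of domains exhausting the half-space model of $\Hy^{n+1}$. On compact subsets of $(0,c')\times B_{30}$, the maps $G_i^{-1}\Psi_i$ subconverge smoothly to a local isometry of the hyperbolic metric. This limit is the restriction of a global isometry, which we absorb into $G_i$. Thus $G_i^{-1}\Psi_i\to\mathrm{id}$.

Take $\chi(x)$ equal to $1$ for $x\le c'/3$ and to $0$ for $x\ge2c'/3$. The map
\[
G_i\circ\big(\mathrm{id}+\chi\cdot(G_i^{-1}\Psi_i-\mathrm{id})\big)
\]
joins $\Psi_i$ to $G_i$. We obtain immersions of $[0,4)\times B_{25}$ whose metrics tend to $\delta$ in $\cC^{t_1}$. By Lemma \ref{inject}, they restrict to charts on $Q_3$. Lemma \ref{fix} now shows that $(0,1)$ is good for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collar}]
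By Lemma \ref{good}, there is $R=R(n,s)$ such that $\|h-\delta\|_{C^s(B_R)}\le R^{-1}$ implies that $(0,1)$ is good. Under the hypotheses of Theorem \ref{thmlocal}, this inequality holds after a linear change of $y$ making $h(0)=\delta$, followed by a dilation by a factor depending only on $n,s,\Lambda$. Theorem \ref{eps} gives the first assertion. For the second, cover $M$ by finitely many such charts and apply Lemma \ref{glue}.
\end{proof}

\subsection{The depth of the interior}

\begin{proof}[Proof of Proposition \ref{depth}]
Suppose that, along a subsequence, there are $q_i\in K_i$ with $d_i=d(q_i,\Sigma_i)\to\infty$. We may assume that the collar metrics converge in $C^2$, and smoothly for $x>0$, to a metric $g=x^2g^+_\infty$.

The first eigenfunction of the conformal Laplacian of $h$ gives a positive $\phi\in C^2(M)$ such that $\phi^{-2}h$ has non-negative scalar curvature. Choose smooth $\phi_i\to\phi$ in $C^2$. We use the following facts from \cite{Lee}, which are also recalled in the proof of \cite[Lemma 4.2]{CG1}. There is a positive solution of $\Delta_+v_i=(n+1)v_i$ on $X_i$ with $v_i-\phi_i/x$ bounded near $M$. The function $f_i=v_i^2-|dv_i|^2$ extends continuously to $\bar X_i$, and
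\begin{equation}\label{lee}
\Delta_+f_i=-2|\nabla^2v_i-v_ig_i^+|^2,\qquad f_i|_M=\frac{R_{\phi_i^{-2}h_i}}{n(n-1)} .
\end{equation}
In particular $f_i\ge-o(1)$ on $X_i$.

Let $\chi(x)$ be a fixed cutoff, equal to $1$ near $x=0$ and supported in $\{x<r/2\}$. By \eqref{lap} and Theorem \ref{collar}, the function $(\Delta_+-n-1)(\chi\phi_i/x)$ is uniformly bounded. The Omori--Yau maximum principle gives
\begin{equation}\label{vbound}
|v_i-\chi\phi_i/x|\le C\quad\text{on }X_i ,
\end{equation}
with $C$ independent of $i$. Thus $v_i\le C$ on $K_i$. The function $\cosh d(q_i,\cdot)$ is a weak supersolution of the equation for $v_i$. Comparison on $B(q_i,d_i)$ gives $v_i(q_i)\le C/\cosh d_i\to0$, and hence $f_i(q_i)\le o(1)$. The minimum principle on $K_i$ then gives $\min_{\Sigma_i}f_i\le o(1)$.

On the connected collar, $v_i$ subconverges to a function $v$. The limit $f=v^2-|dv|^2$ is non-negative and superharmonic, and it vanishes at a point of $\{x=r/2\}$. So $f\equiv0$, and \eqref{lee} gives $\nabla^2v=vg_\infty^+$. Near $M$ we have $v>0$, and we put $\tilde g=v^{-2}g_\infty^+$. The last two identities imply that $1/v$ has unit parallel gradient for $\tilde g$. By \eqref{ricci}, $\tilde g$ is Ricci-flat.

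Write $\tilde g=e^{2u}g$, with $u=-\log(xv)$. By \eqref{vbound} and interior gradient estimates, $du$ is bounded with respect to $g$ near $M$, and $u=-\log\phi$ on $M$. Since $A_{\tilde g}=0$,
\[
\nabla_g^2u=A_g+du\otimes du-\tfrac12|du|^2g .
\]
So $du$ is Lipschitz, and then $u$ is $C^2$ up to $M$. Thus $\tilde g$ is a Ricci-flat $C^2$ metric up to $M$, with a parallel unit vector field normal to $M$. By the Gauss equation, $\phi^{-2}h$ is Ricci-flat. This contradicts (P).
\end{proof}

\subsection{Blow-up in the interior}

\begin{proof}[Proof of Proposition \ref{interior}]
By the Bishop--Gromov theorem, the balls $B(p_i,R+1)$ are uniformly non-collapsed. Suppose that the curvature is unbounded on $B(p_i,R)$. Rescale at a point maximizing $|Rm|\,(R+1-d(p_i,\cdot))^2$ in $B(p_i,R+1)$. A subsequence converges smoothly to a complete, oriented, non-flat, Ricci-flat manifold $E$ with Euclidean volume growth.

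We have $\int_E|Rm|^{(n+1)/2}<\infty$. For $n=3$ this follows from \cite[Theorem 1.13]{CN} by scaling. For even $n$ it follows from the hypothesis. By \cite{BKN}, $E$ is asymptotically locally Euclidean, with end $\R^{n+1}/\Gamma$, where $\Gamma\subset SO(n+1)$ acts freely on $\Sp^n$. By Bishop--Gromov rigidity, $\Gamma\ne1$. For even $n$ there is no such group. So let $n=3$.

\emph{Step 1. The group $\Gamma$.} Let $E_0\subset E$ be a compact core with $\p E_0=\Sp^3/\Gamma$. It embeds in $X_i$ for large $i$. The map $\pi_1(\p E_0)\to\pi_1(E_0)$ is onto. Otherwise a covering of $E$ would have at least two ends, and would be flat by the splitting theorem.

Use coefficients in a field $\F$, and let $\beta_j$ be the Betti numbers of $E_0$. We have $H_1(E_0,\p E_0)=0$, so $\beta_3=0$ by duality; also $\beta_4=0$. By excision, the map $H_2(E_0)\to H_2(E_0,\p E_0)$ factors through $H_2(\bar X_i)\to H_2(\bar X_i,M)$. The latter is zero by \eqref{top}. Therefore
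\[
0\to H_2(E_0,\p E_0)\to H_1(\p E_0)\to H_1(E_0)\to0
\]
is exact, and
\[
\beta_1+\beta_2=\dim(\Gamma^{\rm ab}\otimes\F),\qquad \chi(E_0)=1-\beta_1+\beta_2 .
\]
Taking $\F=\mathbb Q$ shows that $\chi(E_0)=1$ and that the signature $\tau(E_0)$ is zero. Taking $\F=\F_p$ then shows that $\dim(\Gamma^{\rm ab}\otimes\F_p)$ is even for every prime $p$.

By the classification of spherical $3$-manifolds \cite{Mi,Wo}, $\Gamma^{\rm ab}$ is cyclic unless $\Gamma$ is the product of a binary dihedral group of order $8k$ and a cyclic group $\Z_d$ of odd order. In that case $\Gamma^{\rm ab}=\Z_2^2\times\Z_d$. So $\Gamma$ is either perfect, hence binary icosahedral, or binary dihedral of order $8k$. Up to conjugacy in $O(4)$, it is a subgroup of $SU(2)$ of type $E_8$ or $D_{2k+2}$. In both cases the Dynkin diagram has rank $l\ge4$.

\emph{Step 2. The Weyl tensor.} For an oriented Ricci-flat asymptotically locally Euclidean $4$-manifold,
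\[
\frac1{8\pi^2}\int(|W^+|^2+|W^-|^2)=\chi-\frac1{|\Gamma|},\qquad
\frac1{12\pi^2}\int(|W^+|^2-|W^-|^2)=\tau+\eta ,
\]
where $\eta$ depends only on the oriented end \cite{Na}. Kronheimer's hyperk\"ahler manifold with group $\Gamma$ \cite{Kr} has $W^+=0$, $\chi=l+1$ and $\tau=-l$. Hence $3|\eta|=l-2+2/|\Gamma|$. Applied to $E$, the two formulas give $3|\eta|\le2-2/|\Gamma|$. Thus $l<4$, a contradiction.
\end{proof}

\section{Proofs of the main results}

Theorem \ref{thmlocal} is contained in Theorem \ref{collar}.

\begin{proof}[Proof of Corollary \ref{corS}]
In an FG chart write $\rho=xe^u$. Then $u|_M=0$ and
\[
2\langle dx,du\rangle_g+x|du|_g^2=(1-g^{00})/x .
\]
This non-characteristic equation determines the $n$-jet of $u$ at a boundary point from the $n$-jet of $g$. By the Jacobi equation, $g^{(n)}$ is a universal expression in the second fundamental form of $\rho^2g^+=e^{2u}g$ and the derivatives of its curvature of order at most $n-2$. So $g^{(n)}$ is a universal smooth function of the $n$-jet of $g$. Apply Theorem \ref{collar} around each point of $B_{1/2}$.
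\end{proof}

\begin{proof}[Proof of Theorem \ref{thmall}]
Theorem \ref{collar} and Lemma \ref{spaces}(a) give convergence on the collars. Since $\Vol B(p_i,1)\ge c$, a subsequence has a non-collapsed pointed limit $X_\infty$. For non-collapsed limits of Einstein manifolds, the singular set is closed and the convergence is smooth on its complement \cite[Section 7]{CC}. The singular set has codimension at least four \cite{CN}. It lies in the limit of the $K_i$, which is compact by Proposition \ref{depth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} and Corollary \ref{corodd}]
\emph{Step 1. The $K_i$ have bounded diameter in $X_i$.} Under (P) this is Proposition \ref{depth}. In cases (b) and (c), it suffices to bound $\Vol K_i$ from above and the volumes of unit balls from below.

In case (b), conformal invariance gives
\[
c\,\|U\|^2_{L^4(g_i^+)}\le\int_{X_i}(|dU|^2-2U^2)\,dv_{g_i^+},\qquad U\in C_c^\infty(X_i).
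\]
Taking $U=1$ on $K_i$, with a fixed cutoff in the collar, bounds $\Vol K_i$. The same Sobolev inequality bounds the volumes of unit balls from below \cite[Lemma 2.2]{He}.

In case (c), the Gauss--Bonnet formula reads
\[
8\pi^2\chi(\bar X_i)=\int_{K_i}\big(|W^+|^2+|W^-|^2+6\big)\,dv_{g_i^+}+\text{an integral over }\Sigma_i .
\]
The last term is bounded by Theorem \ref{collar}. So $\Vol K_i$ is bounded.

\emph{Step 2. The diffeomorphisms.} By Proposition \ref{interior}, a subsequence of $(X_i,g_i^+,p_i)$ converges smoothly to a manifold $X_\infty$. The maps $\Phi_i$ converge to an embedding $\Phi_\infty$ of $(0,r)\times M$ with compact complement. Attach $M$ by means of $\Phi_\infty$ to obtain $\bar X_\infty$. Interpolate between $\Phi_i\Phi_\infty^{-1}$ and the Cheeger--Gromov maps, as in Step 4 of Lemma \ref{good}. This gives local diffeomorphisms $F_i:\bar X_\infty\to\bar X_i$ equal to the identity on $M$. They are coverings of degree one, hence diffeomorphisms. We pull everything back by $F_i$.

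\emph{Step 3. The conformal factors.} Extend $x$ from a smaller collar to a fixed positive function on $X_\infty$, and write $g_i=e^{2u_i}x^2g_i^+$. Then $u_i=0$ on $M$, and $|\Delta_+u_i|\le Cx$ by \eqref{lap}. On a fixed collar we have $\Delta_+x\le-x$. The maximum principle therefore gives
\[
|u_i|\le C(1+\sup|u_i|)\,x .
\]
If $\sup|u_i|\to\infty$ along a subsequence, then $u_i/\sup|u_i|$ subconverges to a nonzero harmonic function on $X_\infty$ that vanishes at $M$. This is impossible, so the $u_i$ are bounded. Interior estimates, \eqref{lap} and Lemma \ref{linear} with $\kappa=s$ now bound $u_i$ in $\cC^s$. Here $u_i$ is smooth up to $M$ if $n$ is odd, and $s<n$ if $n$ is even. Hence the $g_i$ are uniformly positive and bounded in $C^s(\bar X_\infty)$, and they subconverge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corfinite}]
By Proposition \ref{depth}, $K_i$ is covered by a bounded number of uniformly non-collapsed unit balls. So $\int_{K_i}|Rm|^2\le C$, by \cite[Theorem 1.13]{CN}. On the collar, $\int|W|^2$ is bounded by conformal invariance and Theorem \ref{collar}. By \cite{BKN}, the limit is an orbifold with finitely many singular points.

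Outside small neighborhoods of the singular points, smooth convergence and the collars identify the manifolds $\bar X_i$ with one another. The neck theorem and bubble decomposition of Anderson and Cheeger \cite{AC} take place inside these neighborhoods. They show that, along a subsequence, the identifications extend over them. Thus every subsequence contains two diffeomorphic terms, which proves finiteness.
\end{proof}

\appendix
\section{Gluing boundary charts}

In this appendix $s>2$. Bounds on a metric always include uniform positivity.

\begin{lemm}\label{inject}
Let $\Phi$ satisfy the definition of a chart on $[0,r)\times U$, except that it is only assumed to be an immersion. Suppose that $|g^{00}-1|+x|\nabla^2x|_g\le\frac14$. Then $\Phi$ is injective on the set of points whose $g$-distance from $[0,r)\times\p U$ exceeds $3x$.
\end{lemm}

\begin{proof}
Along a unit speed geodesic $\gamma$ of $x^{-2}g$, the function $\psi=(\log x)'$ satisfies
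\[
\psi'=\psi^2-g^{00}+x^{-1}\nabla^2x(\gamma',\gamma')\le\psi^2-\tfrac34 .
\]
If $\psi(0)\le0$, then $\psi$ stays non-positive, and $\psi\le-\frac12$ after time $1$. Such a geodesic has $g$-length at most $3x(\gamma(0))$. If it starts in the given set, it converges to a point of $\{0\}\times U$.

Suppose that $\Phi(z)=\Phi(z')$ for interior points $z,z'$ of this set. Choose a unit vector at $\Phi(z)$ whose lift at $z$ has $dx=0$. After a change of sign, its lift at $z'$ has $dx\le0$. Both lifts of the corresponding geodesic converge to boundary points, and these points agree because $\Phi(0,y)=y$. Near that point $\Phi$ is injective, so the lifts eventually coincide. Uniqueness of lifts gives $z=z'$.
\end{proof}

\begin{lemm}\label{conf}
Let $U'\Subset U$ be balls, and let $g,g'$ be metrics bounded in $\cC^s((0,r)\times U)$. There is $c>0$, depending only on the bounds and the domains, with the following property. Let $a\le c$, and let $T:[0,a)\times U'\to[0,r)\times U$ be a $C^2$ map, smooth for $x>0$. Suppose that $T^*g'=e^{2u}g$, and that $T=\mathrm{id}$ and $dT=I$ at $x=0$. Then $|dT-I|\le Cx$, and $T$ is bounded in $\cC^{s+1}$, independently of $a$.
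\end{lemm}

\begin{proof}
The transformation laws for the connection and the Schouten tensor are
\begin{equation}\label{prolong}
\begin{aligned}
\p_j\p_kT^l&=\big(\Gamma_{jk}^m+\delta_j^mu_k+\delta_k^mu_j-g_{jk}\nabla^mu\big)\p_mT^l-(\Gamma'^{\,l}_{pq}\circ T)\,\p_jT^p\p_kT^q,\\
\nabla^2u&=A_g-T^*A_{g'}+du\otimes du-\tfrac12|du|^2g .
\end{aligned}
\end{equation}
They express the first derivatives of $Z=(T,dT,du)$ as polynomials in $dT$ and $du$ with bounded coefficients. At $x=0$ we have $u=0$, and the normal derivative of $u$ is determined by the mean curvatures of $g$ and $g'$. So $Z$ is bounded at $x=0$. Integration in $x$ bounds it for $x\le c$. In particular $|dT-I|\le Cx$, and $T^0$ is comparable to $x$ if $c$ is small.

Differentiating \eqref{prolong} gives $|\p^\ell Z|\le C_\ell x^{1-\ell}$ for $\ell\ge1$. So $Z\in\cC^t$ for $0<t<1$. By Lemma \ref{spaces}, if $Z\in\cC^t$ with $t>0$, then $\p Z\in\cC^{\min(t,s-2)}$. Iterating, we obtain $Z\in\cC^{s-1}$. The first equation in \eqref{prolong} then gives $\p^2T\in\cC^{s-1}$.
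\end{proof}

\begin{lemm}\label{develop}
Let $g\in\cC^s(Q_r)$ be a metric with $g=\delta$ at $x=0$, such that $x^{-2}g$ has constant curvature $-1$. Then there is an embedding $T\in\cC^{s+1}(Q_c)$ with $T=\mathrm{id}$ and $dT=I$ at $x=0$, and with $T^*(x^{-2}g)=x^{-2}\delta$. Here $c$ depends only on $r$ and the bounds on $g$.
\end{lemm}

\begin{proof}
Let $G:Q_r\to\Hy^{n+1}\subset\R^{n+1}\cup\{\infty\}$ be a developing map. It is conformal from $g$ to $\delta$. Given $z_0\in Q_r$, compose $G$ with a M\"obius transformation of $\R^{n+1}\cup\{\infty\}$ so that $u(z_0)=0$ and $du(z_0)=0$. Integrating \eqref{prolong} along segments bounds $u$ and $Z$ within a fixed distance of $z_0$. The same equations show that the composition extends there, up to $x=0$, as a $C^2$ immersion. Since $z_0$ is arbitrary, $G$ extends to $x=0$ as a $C^2$ conformal immersion into the sphere.

Vertical segments ending at $x=0$ have infinite hyperbolic length, so $G$ maps $\{x=0\}$ into $\p\Hy^{n+1}$. By Liouville's theorem, this boundary map is M\"obius. After composing with a hyperbolic isometry, we have $G=\mathrm{id}$ at $x=0$, and then $dG=I$ there by conformality. By Lemma \ref{conf}, $G$ has an inverse $T$ on a box of uniform size. Applying Lemma \ref{conf} to $T$ completes the proof.
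\end{proof}

\begin{lemm}\label{glue}
Suppose that finitely many coordinate balls $U_l\subset M$ cover the closure of an open set $U$. Suppose that there are charts on $[0,r)\times U_l$ whose metrics are bounded in $\cC^s$. Then there is a chart on $[0,c)\times U$ whose metric is bounded in $\cC^s$. The constant $c$ and the bounds depend only on $r$, the cover and the given bounds. The new chart is smooth if the given ones are. If, for a sequence of such data in a common coordinate system, the given metrics tend uniformly to $\delta$, then the new metrics tend to $\delta$ in $\cC^t$ for all $t<s$.
\end{lemm}

\begin{proof}
By induction, it suffices to join two charts $\Phi_1,\Phi_2$ over open sets $U_1,U_2$, where $U_2$ is a coordinate ball. We may shrink these sets slightly.

Over a compact subset of $U_1\cap U_2$, the map $T=\Phi_1^{-1}\Phi_2$ is defined for small $x$. It is conformal and is the identity at $x=0$. Both metrics equal $dx^2+h$ there, so $dT=I$ at $x=0$. Lemma \ref{conf} keeps $T$ in a compact subset of the domain of $\Phi_1$. By continuation in $x$, the map $T$ is therefore defined, and bounded in $\cC^{s+1}$, up to a uniform height.

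Choose a cutoff $\chi(y)$ that passes from $0$ to $1$ within the overlap. The map
\[
\Phi_1\circ V,\qquad V=\mathrm{id}+\chi\cdot(T-\mathrm{id}),
\]
equals $\Phi_1$ where $\chi=0$ and $\Phi_2$ where $\chi=1$. Since $dV=I+O(x)$, it is an immersion up to a uniform height. If $g$ is the metric of $\Phi_1$, the new metric is $(x/V^0)^2V^*g$, which is bounded in $\cC^s$ by Lemma \ref{spaces}. By Lemma \ref{inject}, the joined map is injective after a uniform decrease of the height.

In the last situation of the lemma, every limit of the maps $T$ is a local hyperbolic isometry fixing an open part of the boundary, hence is the identity. So the new metrics tend uniformly to $\delta$, and Lemma \ref{spaces}(a) gives convergence in $\cC^t$.
\end{proof}

\end{document}
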